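\documentclass[12pt,reqno,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,hyperref}

\setlist[enumerate]{label=(\alph*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathbb G}
\newcommand{\cC}{\mathcal C}
\newcommand{\sP}{\mathsf P}
\newcommand{\sF}{\mathsf F}
\newcommand{\defeq}{\coloneqq}
\let\phi\varphi
\let\eps\varepsilon
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiterX{\inp}[2]{\langle}{\rangle}{#1, #2}

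\begin{document}

\title[Critical exponents for the GFF on nonamenable graphs]
{Critical exponents for level-set percolation of the Gaussian free field
on nonamenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine the critical exponents for the level sets of the discrete
  Gaussian free field on every nonamenable Cayley graph, and more generally
  on every nonamenable unimodular transitive graph. The percolation
  probability is continuous and equals $(h^*-h)^{1+o(1)}$ below the
  critical height $h^*$. At $h^*$, the cluster of the origin has at least
  $t$ vertices with probability $t^{-1/2+o(1)}$. Above $h^*$, the $k$-th
  moment of its size is $(h-h^*)^{1-2k+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the level sets of the discrete Gaussian free field at
and near their percolation threshold. We show that on every nonamenable
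Cayley graph the volume of the critical cluster, the percolation
probability and the moments of the subcritical cluster have the mean-field
exponents. No assumption is made on the group, on its generators, or on the
size of the spectral gap.

Level sets of the free field are a basic example of percolation with strong
correlations, going back to \cite{BLM87}. On $\mathbb Z^d$, $d\ge3$, the
phase transition is non-trivial \cite{RS13} and sharp \cite{DGRS23}. Near
the critical height only one-sided estimates are available, such as the
power-law lower bound on the percolation probability in \cite{Mui22}. The
continuity of the transition, recently proved for Bernoulli percolation
through the reduction of \cite{KN24} (see \cite{Gou26} and its references),
appears to be open for the free field on $\mathbb Z^3$, and we do not settle
it here. The field on the metric graph has an exact structure that gives
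access to exponents \cite{DPR23,CD23}, but this structure is not shared by
the discrete level sets.

For the discrete field, the exponents are known on regular trees. Building
on \cite{Szn16,AC20}, \v Cern\'y and Locher \cite{CL23} proved that there
the critical cluster has a volume tail asymptotic to a multiple of
$t^{-1/2}$, and that the percolation probability vanishes linearly at the
threshold. They identified the scaling limit in \cite{CL25}. These works
rely on the fact that on a tree the cluster is a multi-type branching
process. It is natural to expect that nonamenability alone forces the same
exponents. For Bernoulli percolation this was a long-standing problem,
originating in \cite{BS96}. It was solved for hyperbolic graphs in
\cite{Hut19}, and in general only recently, in \cite{OAI26}.

Neither approach carries over directly to the free field on a general
nonamenable graph. There is no branching structure, and the BK inequality,
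which underlies the passage from the triangle condition to exponents, is not
available. Moreover, the covariance is not summable. For this reason even
the mean-field lower bounds, which Bernoulli percolation satisfies on every
transitive graph, require a new argument. What we use instead is that the
covariance is a bounded operator on $\ell^2$.

Our upper bounds come from gluing clusters into chains. The scheme of that
step is taken from \cite{OAI26}: if large clusters were too likely, one could
keep improving the ratio between the cost of a connection and the extent to
which it disperses its endpoint, the multiplicities being controlled by the
number of bridges. In \cite{OAI26} this is done by exchanging pieces between
independent percolation configurations. We replace the exchanges by a
first-moment construction and by comparisons of Gaussian densities. The
count of bridges rests on a Gaussian form of the two-ghost inequality of
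\cite{AKN87,Hut20a,Hut21}. Our lower bounds use decision trees, as in
\cite{DRT19,Hut20b}. The new point there is to freeze the long-range part of
the field, and to control its effect by hypercontractivity and mass
transport.

\section{Model and results}

Let $\GG$ be an infinite, connected, simple, vertex-transitive graph with
vertex set $V$, finite degree $d$, and a fixed root $o$. Let $\sP$ be the
transition matrix of its simple random walk. We call a function of vertices
and of sets of vertices \emph{invariant} if it is preserved by all
automorphisms of $\GG$. Throughout the paper we assume that $\GG$ is
\emph{nonamenable},
\begin{equation}
  \label{eq:rho}
  \rho\defeq\norm{\sP}_{\ell^2(V)\to\ell^2(V)}<1,
\end{equation}
and \emph{unimodular}, that is, the mass-transport principle
\begin{equation}
  \label{eq:mtp}
  \sum_{y\in V}m(o,y)=\sum_{x\in V}m(x,o)
\end{equation}
holds for every invariant $m:V^2\to[0,\infty]$. Both assumptions hold for
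every Cayley graph of a finitely generated nonamenable group, see
\cite[Chapters 6 and 8]{LP16}.

The Gaussian free field $\phi=(\phi_x)_{x\in V}$ is the centred Gaussian
field, with law $P$, whose covariance is
\begin{equation}
  E[\phi_x\phi_y]=g(x,y)\defeq\sum_{k\ge0}\sP^k(x,y).
\end{equation}
Given a height $h\in\R$, a vertex $x$ is \emph{open} if $\phi_x\ge h$ and
\emph{closed} otherwise. We write $\cC_x^h$ for the connected component of
open vertices containing $x$, which is empty if $x$ is closed. The
percolation probability and the critical height are
\begin{equation}
  \theta(h)\defeq P[\abs{\cC_o^h}=\infty],\qquad
  h^*\defeq\inf\{h\in\R:\theta(h)=0\}.
\end{equation}

We first record that the phase transition is continuous. This is an
intermediate step towards the other two theorems.

\begin{theorem}
  \label{thm:cont}
  The critical height is finite, and $\theta$ is continuous on $\R$. In
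  particular, $\theta(h^*)=0$.
\end{theorem}

Our first main result gives the volume exponent of the critical cluster.

\begin{theorem}
  \label{thm:tail}
  As $t\to\infty$,
  \begin{equation}
    P[\abs{\cC_o^{h^*}}\ge t]=t^{-1/2+o(1)}.
  \end{equation}
\end{theorem}

The second one describes both sides of the transition.

\begin{theorem}
  \label{thm:near}
  As $h\uparrow h^*$,
  \begin{equation}
    \label{eq:beta}
    \theta(h)=(h^*-h)^{1+o(1)}.
  \end{equation}
  For every integer $k\ge1$, as $h\downarrow h^*$,
  \begin{equation}
    \label{eq:gamma}
    E\big[\abs{\cC_o^h}^k\big]=(h-h^*)^{1-2k+o(1)}.
  \end{equation}
\end{theorem}

\begin{remark}
  In the usual notation, the exponents $\beta$, $\gamma$, $\delta$ and
  $\Delta$ exist, with $\beta=\gamma=1$ and $\delta=\Delta=2$. The values of
  $\beta$ and $\delta$ are those found for regular trees in \cite{CL23}.
\end{remark}

\begin{remark}
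  We identify exponents only. On trees, \cite{CL23} also gives the leading
  constants, and for Bernoulli percolation \cite{OAI26} gives bounds up to
  constants and a phase of non-uniqueness. We prove neither for the free
  field on general $\GG$, and we do not treat non-unimodular graphs.
\end{remark}

The paper is organised as follows. Section~\ref{sec:notation} collects the
Gaussian estimates that replace independence. In Section~\ref{sec:cont} we
bound the probability that two large clusters touch, and deduce
Theorem~\ref{thm:cont}. Sections~\ref{sec:upper} and~\ref{sec:lower} prove
the upper and the lower bound of Theorem~\ref{thm:tail}.
Theorem~\ref{thm:near} is derived in Section~\ref{sec:near}.

\section{Notation and useful results}
\label{sec:notation}

We fix an arbitrary bounded interval $J\subset\R$ and take $h\in J$. The
letters $c,C$ denote positive finite constants that may depend on $\GG$ and
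$J$, and any further dependence is indicated. We often omit $h$, and
abbreviate $\cC=\cC_o^h$. We set
\begin{equation}
  \begin{gathered}
  \theta_n(h)\defeq P[\abs\cC\ge n],\qquad
  S_n(h)\defeq E[\abs\cC\wedge n]=\sum_{k=1}^n\theta_k(h),\\
  \chi_n(h)\defeq E[\abs\cC;\abs\cC\le n].
  \end{gathered}
\end{equation}
For $A,B\subset V$, let $\partial A$ be the outer vertex boundary,
$\bar A\defeq A\cup\partial A$, and
$g(A,B)\defeq\sum_{x\in A,y\in B}g(x,y)$. The ball of radius $r$ around $x$
is $B(x,r)$, and $\norm\cdot$ is the operator norm on $\ell^2(V)$.

We use \eqref{eq:mtp} in the following way: in an invariant sum over several
vertices, one of which is fixed at $o$, we may choose which one is fixed. In
particular, a non-negative invariant kernel has equal row and column sums,
so that its norm is at most its row sum. Further, for such a kernel $O$ and
any $w\ge0$ with $w(0)=w(\infty)=0$,
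\begin{equation}
  \label{eq:average}
  E\Big[w(\abs\cC)\sum_{u\in\cC}O(o,u)\Big]
  =E\Big[w(\abs\cC)\frac{\inp{1_\cC}{O1_\cC}}{\abs\cC}\Big]
  \le\norm O\,E[w(\abs\cC)].
\end{equation}

The operator $G=(I-\sP)^{-1}$ with kernel $g$ satisfies
$1/2\le G\le(1-\rho)^{-1}$. Since $g(u,v)\ge g(u',v)/d$ for neighbours
$u,u'$,
\begin{equation}
  \label{eq:harnack}
  g(u,v)\ge d^{-\dist(u,v)}\qquad\text{and}\qquad
  g(\bar A,\bar B)\le Cg(A,B).
\end{equation}
If $\abs K\le N$ and $N\ge2$, then
\begin{equation}
  \label{eq:logN}
  g(\{x\},K)\le\sum_{k\ge0}\min(1,\rho^k\sqrt N)\le C\log N.
\end{equation}
For finite $K$, the matrix $G_K=(g(x,y))_{x,y\in K}$ is the Green function
of the walk observed at its visits to $K$. Thus $I-G_K^{-1}$ is
substochastic. Consequently, $G_K^{-1}$ has absolute row sums at most $2$,
and $\capa(K)\defeq\inp{1}{G_K^{-1}1}\le\abs K$.

A \emph{pattern} $\omega$ with finite support $K$ prescribes for each vertex
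of $K$ whether it is open or closed. We write $E_\omega=E_\omega^h$ for the
event that the pattern occurs. For instance, $\{\cC_x=A\}$ is a pattern with
support $\bar A$ whenever $A\ni x$ is finite and connected. With
$M_K\defeq\inp1{G_K^{-1}\phi_K}$, a shift of the Gaussian density gives
\begin{equation}
  \label{eq:CM}
  P[E_\omega^{h-s}]=E\big[e^{sM_K-s^2\capa(K)/2};E_\omega^h\big],
  \qquad s\in\R.
\end{equation}
On $\{1\le\abs\cC<\infty\}$ we set $M\defeq M_{\bar\cC}$. The first lemma
draws two consequences of \eqref{eq:CM}. Part (a) is a variant of the
entropic bounds of \cite{DM23}.

\begin{lemma}
  \label{lem:window}
  \begin{enumerate}
    \item If $\eps\in(0,1)$ and $\abs{h-h'}\le n^{-1/2}$, then
    \begin{equation*}
      \theta_n(h')\le C_\eps\theta_n(h)^{1-\eps}\quad\text{and}\quad
      S_n(h')/n\le C_\eps\big(S_n(h)/n\big)^{1-\eps}.
    \end{equation*}
    \item Let $m\ge1$, $B=\{m\le\abs\cC<2m\}$ and
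    $\Psi(p)\defeq p\sqrt{\log(e/p)}$. Then
    $E[\abs M;B]\le C\sqrt m\,\Psi(P[B])$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (a) Reveal the state of $o$, and then, one at a time and by a fixed rule,
  the states of neighbours of revealed open vertices. Stop when $n$ open
  vertices have been found or no candidate is left. The possible outcomes
  are patterns on at most $dn+1$ vertices, which partition the probability
  space at every height. Let $K$ be the set revealed at height $h$ and
  $\Lambda_s=\exp(sM_K-s^2\capa(K)/2)$. By \eqref{eq:CM}, $E[\Lambda_s]=1$
  and $\theta_n(h-s)=E[\Lambda_s;\abs\cC\ge n]$. As
  $\Lambda_s^q\le\Lambda_{qs}\exp(q^2s^2(dn+1)/2)$, H\"older's inequality
  with $q=1/\eps$ gives the first bound. That bound applies to every
  $\theta_k$, $k\le n$, and Jensen's inequality yields the second one.

  (b) Summing \eqref{eq:CM} over the possible clusters gives
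  $E[e^{\pm sM};B]\le e^{Cs^2m}$. By Jensen's inequality,
  $sE[\abs M\mid B]\le\log(2/P[B])+Cs^2m$ for $s>0$. Take
  $s^2=\log(e/P[B])/m$.
\end{proof}

Note that $\Psi$ is increasing on $[0,1]$ and $\Psi\le1$. Next we show that
conditioning on a pattern cannot make the field very large.

\begin{lemma}
  \label{lem:moment}
  If $\omega$ is a pattern on at most $N\ge2$ vertices, then
  $E[\phi_x^2\mid E_\omega]\le C\sqrt{\log N}$ for all $x\in V$.
\end{lemma}

\begin{proof}
  The event $E_\omega$ is convex. Hence, by the Brascamp--Lieb inequality
  \cite[Theorem~5.1]{BL76}, conditioning on it does not increase the centred
  moments of order at least one of a linear functional of $\phi$. It thus
  suffices to show that $m(x)\defeq E[\phi_x\mid E_\omega]$ satisfies
  $\abs{m}\le C(\log N)^{1/4}$. By symmetry we only bound $m$ from above.

  Given the field off $x$, the variable $\phi_x$ is Gaussian with mean
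  $\sP\phi(x)$ and variance one. So $(I-\sP)m(x)\le0$, unless $\omega$
  requires $x$ to be open. In that case
  \begin{equation*}
    (I-\sP)m(x)=E[r(X)\mid E_\omega],\qquad X=\sP\phi(x)-h,\quad
    r(u)=E[Z\mid Z\ge-u],
  \end{equation*}
  where $Z$ is standard normal. We have $r(u)\le1+u_-$ for all $u$, and
  $r(u)\le e^{-u^2/2}$ for $u\ge0$. Given $E_\omega$, the variable $X$ has
  mean $\mu=\sP m(x)-h$ and a bounded centred fourth moment. Therefore
  $E[r(X)\mid E_\omega]$ is at most $C+\mu_-$ in general, and at most
  $C\mu^{-3}$ if $\mu\ge1$.

  The first bound shows that $m(x)\le\max(\sP m(x),h)+C$. Hence, if $T$
  exceeds a suitable constant and $m(x)>T$, then $\mu\ge T/2$, and the
  second bound applies. With $K$ the support of $\omega$, it follows that
  $v=(m-T)_+$ satisfies $(I-\sP)v\le CT^{-3}1_K$ on $V$. The function $m$ is
  a linear combination of the functions $g(\cdot,y)$, $y\in K$, so $v$ has
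  finite support. Applying $G$ and using \eqref{eq:logN}, we get
  $m\le T+CT^{-3}\log N$. Take $T=C(\log N)^{1/4}$.
\end{proof}

The last lemma of this section contains our substitutes for finite energy
and for independence.

\begin{lemma}
  \label{lem:patterns}
  Assume that the patterns below involve at most $N\ge2$ vertices in total.
  \begin{enumerate}
    \item If $x$ is not in the support of $\omega$, then the density of
    $\phi_x$ given $E_\omega$ is at least $\exp(-C\sqrt{\log N})$ on
    $[h-1,h+1]$. Hence, if $\omega'$ extends $\omega$ by $r$ vertices, then
    $P[E_{\omega'}]\ge\exp(-Cr\sqrt{\log N})P[E_\omega]$.
    \item If $\omega_1,\dots,\omega_k$ have disjoint supports
    $K_1,\dots,K_k$, then
    \begin{equation*}
      P\Big[\bigcap_iE_{\omega_i}\Big]\ge
      \exp\Big(-C\sqrt{\log N}\sum_{i\ne j}g(K_i,K_j)\Big)
      \prod_iP[E_{\omega_i}].
    \end{equation*}
  \end{enumerate}
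\end{lemma}

\begin{proof}
  (a) The density at $t$ is
  $(2\pi)^{-1/2}E[\exp(-(t-\sP\phi(x))^2/2)\mid E_\omega]$. Apply Jensen's
  inequality and Lemma~\ref{lem:moment}.

  (b) Let $\Sigma=G_{\cup K_i}$, and let $D$ be the block-diagonal matrix
  with blocks $G_{K_i}$. Under $\tilde P$, let the vectors $\phi_{K_i}$ be
  independent, with laws $P[\,\cdot\mid E_{\omega_i}]$. Since
  $D^{-1}-\Sigma^{-1}=D^{-1}(\Sigma-D)\Sigma^{-1}$,
  \begin{equation*}
    \frac{P[\cap_iE_{\omega_i}]}{\prod_iP[E_{\omega_i}]}
    =\Big(\frac{\det D}{\det\Sigma}\Big)^{1/2}\tilde E\Big[\exp\Big(
    \tfrac12\inp[\big]{D^{-1}\phi}{(\Sigma-D)\Sigma^{-1}\phi}\Big)\Big].
  \end{equation*}
  Fischer's inequality gives $\det D\ge\det\Sigma$. Both $D^{-1}$ and
  $\Sigma^{-1}$ have absolute row sums at most $2$. So, by
  Lemma~\ref{lem:moment}, all coordinates of $D^{-1}\phi$ and
  $\Sigma^{-1}\phi$ have second moment at most $C\sqrt{\log N}$ under
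  $\tilde P$. The entries of $\Sigma-D$ are non-negative and sum to
  $\sum_{i\neq j}g(K_i,K_j)$. Jensen's inequality finishes the proof.
\end{proof}

\section{Percolation probability at the critical height}
\label{sec:cont}

In this section we prove Theorem~\ref{thm:cont}. It follows from a
polynomial bound on the size of finite clusters which is uniform in the
height. The argument adapts that of \cite{Hut20a} to the free field; see
\cite{BLPS99} for the original result on Bernoulli percolation.

Let $P^z\defeq P[\,\cdot\mid\phi_z=h]$, and let $p(h)$ be the density of
$\phi_o$ at $h$. Denote by $\cC_1,\cC_2,\dots$ the distinct clusters
adjacent to $o$ when $o$ is declared closed. There are at most $d$ of them.
With $f_n(s)\defeq1-e^{-s/n}$ and $f_n(\infty)\defeq1$, set
\begin{equation}
  Y_n\defeq\max\big\{f_n(\abs{\cC_i})f_n(\abs{\cC_j}):
  i\ne j,\ \abs{\cC_i}<\infty\big\},
\end{equation}
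where $\max\emptyset=0$.

\begin{lemma}
  \label{lem:twoghost}
  For all $n\ge1$,
  \begin{equation}
    \label{eq:twoghost}
    p(h)E^o[Y_n]\le\frac Cn+C\sum_{m\in\{1,2,4,\dots\}}
    \frac{\sqrt m}{m\vee n}\,\Psi\big(P[m\le\abs\cC<2m]\big).
  \end{equation}
  In particular, $p(h)E^o[Y_n]\le Cn^{-1/2}$.
\end{lemma}

\begin{proof}
  Let $A\ni o$ be finite and connected, let $\omega$ be the pattern
  $\{\cC=A\}$, and let $\omega\setminus z$ be its restriction to
  $\bar A\setminus\{z\}$. We compute $\frac{d}{dh}P[E^h_\omega]$ directly
  and from \eqref{eq:CM}. This gives
  \begin{equation*}
    p(h)\Big(\sum_{z\in\partial A}P^z[E_{\omega\setminus z}]
    -\sum_{z\in A}P^z[E_{\omega\setminus z}]\Big)=-E[M;\cC=A].
  \end{equation*}
  Let $f$ be a finitely supported function on $\{1,2,\dots\}$, and put
  $f(\infty)=0$. We multiply by $f(\abs A)/\abs A$, sum over $A$, and use
  mass transport to fix $z$ at $o$. With $\Sigma=1+\sum_i\abs{\cC_i}$, the
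  result is
  \begin{equation}
    \label{eq:akn}
    p(h)E^o\Big[\sum_if(\abs{\cC_i})-f(\Sigma)\Big]
    =-E\Big[M\frac{f(\abs\cC)}{\abs\cC};1\le\abs\cC<\infty\Big].
  \end{equation}
  By Lemma~\ref{lem:window}(b), $\abs M/\abs\cC$ is integrable on
  $\{1\le\abs\cC<\infty\}$. So, by dominated convergence, \eqref{eq:akn}
  also holds for $f(s)=f_n(s)1_{s<\infty}$.

  For this $f$, the integrand on the left is at least $Y_n-1/n$. This is
  clear if $\Sigma=\infty$. Otherwise it follows from the subadditivity of
  $f_n$ and the identity $f_n(a)+f_n(b)-f_n(a+b)=f_n(a)f_n(b)$. On the right
  we use $f_n(s)/s\le1/(s\vee n)$ and Lemma~\ref{lem:window}(b). The last
  claim holds because $\Psi\le1$.
\end{proof}

\begin{proposition}
  \label{prop:apriori}
  There is $\alpha=\alpha(\GG,J)\in(0,1)$ such that
  $P[n\le\abs{\cC_o^h}<\infty]\le Cn^{-\alpha}$ for all $h\in J$ and
  $n\ge1$.
\end{proposition}

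\begin{proof}
  Let $F(x)$ be the indicator of $\{n\le\abs{\cC_x}<\infty\}$ and
  $u=E[F(o)]$. For $k\ge1$, mass transport and \eqref{eq:average} give
  \begin{gather*}
    \sum_x\sP^{2k}(o,x)E[F(o)F(x)]=E\big[(\sP^kF(o))^2\big]\ge u^2,\\
    \sum_x\sP^{2k}(o,x)P[x\in\cC,\abs\cC<\infty]\le\rho^{2k}.
  \end{gather*}
  Hence there is $x\in B(o,2k)$ such that, with probability at least
  $u^2-\rho^{2k}$, the vertices $o$ and $x$ lie in distinct finite clusters
  of size at least $n$.

  Fix a geodesic $o=z_0,z_1,\dots,z_l=x$. On the above event, open
  $z_1,z_2,\dots$ successively, until the cluster of $o$ becomes infinite or
  contains $x$. If this happens at step $j$, then the following event $E_j$
  occurs: when $z_1,\dots,z_{j-1}$ are declared open and $z_j$ closed, $z_j$
  is adjacent to two distinct clusters of size at least $n$, at least one of
  them finite. Thus $u^2\le\rho^{2k}+\sum_{j\le l}P[E_j]$.

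  The event $E_j$ depends only on the field off $S=\{z_1,\dots,z_j\}$. Given
  that field, $\phi_S$ is Gaussian. Its inverse covariance is the
  restriction of $I-\sP$ to $S$, which has spectrum in $[1-\rho,2]$, and the
  squared norm of its mean is at most $CX$, where
  $X=\sum_{y\in\partial S}\phi_y^2$. So its density on $[h,h+1]^S$ is at
  least $e^{-Ck-CX}$, and
  \begin{equation*}
    E[e^{-Ck-CX};E_j]\le p(h)P^{z_j}[E_j,\ z_1,\dots,z_{j-1}\text{ open}]
    \le Cp(h)E^o[Y_n]\le Cn^{-1/2}.
  \end{equation*}
  The variable $(1-\rho)X$ is stochastically dominated by a $\chi^2$
  variable with $2dk$ degrees of freedom. Therefore
  $P[X>Ck]\le\rho^{2k}/(2k)$ for a suitable $C$. Altogether,
  $u^2\le2\rho^{2k}+e^{Ck}n^{-1/2}$. Choose $k=\lceil c\log n\rceil$ with
  $c$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
  For finite $K$, the sum of $\phi$ over $K$ has variance at most
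  $\abs K/(1-\rho)$. So, for $t\ge0$, each of the events
  $\{\phi\ge t\text{ on }K\}$ and $\{\phi<-t\text{ on }K\}$ has probability
  at most $\exp(-(1-\rho)t^2\abs K/2)$. A union bound over paths shows that
  $\theta(t)=0$ for large $t$. There are at most $d^{2n}$ connected sets
  $A\ni o$ with $\abs A=n$, and $\abs{\partial A}\ge(1-\rho)n$ for each of
  them, by \eqref{eq:rho}. A union bound over these sets shows that
  $\theta(-t)>0$ for large $t$. Hence $h^*$ is finite.

  Each $\theta_n$ is continuous. By Proposition~\ref{prop:apriori},
  $\theta_n\to\theta$ uniformly on bounded intervals, and so $\theta$ is
  continuous. Since it vanishes on $(h^*,\infty)$, it vanishes at $h^*$.
\end{proof}

\section{Upper bound on the size of the critical cluster}
\label{sec:upper}

The aim of this section is to improve the exponent $\alpha$ of
Proposition~\ref{prop:apriori} to the optimal value. The height $h$ is fixed
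throughout, and need not be critical.

\begin{proposition}
  \label{prop:upper}
  For every $h\in\R$, $\chi_n(h)\le n^{1/2+o(1)}$ as $n\to\infty$.
\end{proposition}

We will build large clusters as chains of smaller ones. Inserting a cluster
of size $n$ into a chain multiplies the total weight by $\chi_n$, and
multiplies the number of ways to cut the result back into pieces by about
$n^{1/2}$. If the proposition were false, each insertion would be a net
gain. Large pieces have to be kept apart by spacers, which are costly, but
the gain can be used to manufacture cheaper spacers. This cannot go on
forever, which will be the contradiction.

For a finite connected set $A$ and $x,y\in A$, let $b_A(x,y)$ be the number
of vertices, $x$ and $y$ included, that lie on every path from $x$ to $y$ in
$A$. We begin by bounding this number. Set
\begin{equation}
  \sigma\defeq\limsup_{n\to\infty}\frac{\log\chi_n}{\log n}\le1.
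\end{equation}

\begin{lemma}
  \label{lem:bridges}
  If $\sigma>1/2$, then
  $E\big[\sum_{y\in\cC}b_\cC(o,y);\abs\cC\le n\big]\le n^{\sigma+1/2+o(1)}$.
\end{lemma}

\begin{proof}
  By mass transport, we may fix the separating vertex at $o$. The
  expectation is then at most
  \begin{equation*}
    2\chi_n+E\Big[\sum_{i\ne j}\abs{\cC_i}\abs{\cC_j};1\le\abs\cC\le n\Big].
  \end{equation*}
  If $\omega$ is the pattern $\{\cC=A\}$ with $\abs A\le n$, then
  Lemma~\ref{lem:patterns}(a) gives
  $P[E_\omega]\le P[E_{\omega\setminus o}]\le
  n^{o(1)}p(h)P^o[E_{\omega\setminus o}]$, uniformly in $A$. The events
  $E_{\omega\setminus o}$ are disjoint, and on each of them
  $\sum_{i\neq j}\abs{\cC_i}\abs{\cC_j}\le Cn^2Y_n$. So the last expectation
  is at most $n^{2+o(1)}p(h)E^o[Y_n]$. Finally,
  $P[m\le\abs\cC<2m]\le\chi_{2m}/m\le m^{\sigma-1+o(1)}$. As
  $1/2<\sigma\le1$, the right-hand side of \eqref{eq:twoghost} is at most
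  $n^{\sigma-3/2+o(1)}$.
\end{proof}

We now define the building blocks of the chains. A \emph{link of size $N$}
is an invariant function $q$, not identically zero, of triples $(x,A,y)$
with $A$ connected, $\abs A\le N$ and $x,y\in A$, such that
\begin{equation}
  \label{eq:link}
  0\le q(x,A,y)\le P[\cC_x=A].
\end{equation}
Its \emph{kernel}, \emph{mass} and \emph{contraction} are
\begin{equation}
  Q(x,y)\defeq\sum_Aq(x,A,y),\qquad \abs q\defeq\sum_yQ(o,y),\qquad
  \kappa(q)\defeq\norm Q/\abs q.
\end{equation}
Note that $\abs q\le N$ and $\kappa(q)\le1$. The link has \emph{length $b$}
if $b_A(x,y)\le b$ whenever $q(x,A,y)>0$. The kernels
\begin{equation}
  J^-(x,u)\defeq\frac1{\abs q}\sum_{A\ni u}\sum_yq(x,A,y),\qquad
  J^+(y,u)\defeq\frac1{\abs q}\sum_{A\ni u}\sum_xq(x,A,y)
\end{equation}
describe the set $A$ as seen from its two ends. Their row sums, and thus
their norms, are at most $N$. The link has \emph{width $D$} if, for both
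signs and all bounded non-negative invariant kernels $O$,
\begin{equation}
  \label{eq:width}
  \sum_uJ^\pm(o,u)O(o,u)\le D\norm O.
\end{equation}
Size, length and width are upper bounds. A link of size $N$ always has
length $N$ and width $N$.

Given links $q_1,\dots,q_k$ and an integer $\ell\ge1$, we sample a
\emph{chain} as follows. Put $x_1=o$. Given $x_i$, draw $(A_i,y_i)$ with law
$q_i(x_i,\cdot,\cdot)/\abs{q_i}$. If $i<k$, run a simple random walk
$\gamma_i$ for $3\ell$ steps from $y_i$, and put $x_{i+1}=\gamma_i(3\ell)$.
The \emph{parts} of the chain are the sets $A_i$, to which we assign the time
$t_i\defeq3\ell(i-1)$, and the singletons $\{\gamma_i(t)\}$, $0<t<3\ell$,
with time $t_i+t$. Each $A_i$ inherits the size and the width of $q_i$, and
singletons have size and width one. Two parts are \emph{remote} if their
times differ by at least $\ell$. Let
\begin{equation}
  \mathcal I\defeq\sum_{\{U,U'\}\text{ remote}}g(U,U').
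\end{equation}

\begin{lemma}
  \label{lem:interaction}
  Let $U,U'$ be remote parts with sizes $N,N'$ and widths $D,D'$. Then
  \begin{equation}
    E[g(U,U')]\le C\rho^\ell\min(DN',D'N)\prod_j\kappa(q_j),
  \end{equation}
  where the product is over all $j$ such that $A_j$ lies strictly between
  $U$ and $U'$ in the chain.
\end{lemma}

\begin{proof}
  Say that $U$ comes first. The transition kernel $R$ from the exit point of
  $U$ to the entry point of $U'$ is a product of at least $\ell$ factors
  $\sP$ and of the kernels $Q_j/\abs{q_j}$ in between. So
  $\norm R\le\rho^\ell\prod_j\kappa(q_j)$. Let $J^+$ be the kernel belonging
  to $U$ and $J^-$ the one belonging to $U'$; for a singleton this is the
  identity. Fixing at $o$ the exit point of $U$, or else the entry point of
  $U'$, we obtain
  \begin{equation*}
    E[g(U,U')]=\sum_uJ^+(o,u)(RJ^-G)(o,u)=\sum_vJ^-(o,v)(R^TJ^+G)(o,v).
  \end{equation*}
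  The claim follows from \eqref{eq:width}.
\end{proof}

The next lemma is the heart of the argument. It turns a weakly interacting
chain into a single link.

\begin{lemma}
  \label{lem:chain}
  Let $k\ge2$, let $q_i$ have size $N_i$ and length $b_i$, and suppose that
  $E[\mathcal I]\le d^{-3}/2$. Then there is a link $q$ of size
  $N=3k\ell+\sum_iN_i$ such that
  \begin{equation}
    \kappa(q)\le2\prod_{i=1}^k\kappa(q_i)\qquad\text{and}\qquad
    \abs q\ge e^{-Ck\ell\sqrt{\log N}}\prod_{i=1}^k\frac{\abs{q_i}}{b_i}.
  \end{equation}
\end{lemma}

\begin{proof}
  Call a chain \emph{good} if $\mathcal I<d^{-3}$. This has probability at
  least $1/2$. By \eqref{eq:harnack}, remote parts of a good chain are at
  distance at least $4$.

  \emph{Step 1: the glued set.} Consider a good chain $\xi$. For $i<k$, the
  sets $H_i=\gamma_i[0,\ell]$ and $T_i=\gamma_i[2\ell,3\ell]$ are at
  distance at least $4$. Let $\pi_i$ be a shortest path from $H_i$ to $T_i$
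  in the subgraph induced by the trace of $\gamma_i$. We break ties using
  the time indices of $\gamma_i$, so that the choice commutes with
  automorphisms. Set
  \begin{equation*}
    A(\xi)\defeq\bigcup_{i\le k}A_i\cup\bigcup_{i<k}(H_i\cup\pi_i\cup T_i).
  \end{equation*}
  This is a connected set with at most $N$ vertices. Let $z_i$ be the second
  interior vertex of $\pi_i$. We claim that $A(\xi)\setminus\{z_i\}$ has
  exactly two components, one containing $A_1,\dots,A_i$ and the other
  $A_{i+1},\dots,A_k$. Indeed, parts with time at most $t_i+\ell$ are remote
  from parts with time at least $t_i+2\ell$. The interior vertices of
  $\pi_i$ have times in $(t_i+\ell,t_i+2\ell)$, so they are remote from all
  parts with time outside $(t_i,t_{i+1})$. Finally, by minimality, $\pi_i$
  has no chords, only its first interior vertex is adjacent to $H_i$, and
  only its last one is adjacent to $T_i$.

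  \emph{Step 2: its probability.} The sets $\bar A_i$ are disjoint, and
  $\sum_{i\ne j}g(\bar A_i,\bar A_j)\le C$ by \eqref{eq:harnack}. Let $S$ be
  the set of vertices within distance one of some $\gamma_i$, so that
  $\abs S\le Ck\ell$. Outside $S$, the pattern $\{\cC_{x_1}=A(\xi)\}$ only
  makes requirements that are also made by $\bigcap_i\{\cC_{x_i}=A_i\}$. By
  both parts of Lemma~\ref{lem:patterns} and by \eqref{eq:link},
  \begin{equation}
    \label{eq:glued}
    P[\cC_{x_1}=A(\xi)]\ge e^{-Ck\ell\sqrt{\log N}}\prod_iP[\cC_{x_i}=A_i]
    \ge e^{-Ck\ell\sqrt{\log N}}w(\xi),
  \end{equation}
  where $w(\xi)\defeq d^{-3\ell(k-1)}\prod_iq_i(x_i,A_i,y_i)$.

  \emph{Step 3: multiplicity.} Fix $(x,A,y)$. We count the good chains $\xi$
  with $w(\xi)>0$ and $(x_1,A(\xi),y_k)=(x,A,y)$. The vertices lying on
  every path from $x$ to $y$ in $A$ are linearly ordered, and
  $z_1,\dots,z_{k-1}$ are among them. Removing $z_1,\dots,z_{k-1}$ leaves
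  $k$ components. The $i$-th of them contains $A_i$ and is contained in
  $A_i\cup\gamma_{i-1}\cup\gamma_i$, where $\gamma_0$ and $\gamma_k$ are
  empty. A separating vertex in this component either belongs to
  $\gamma_{i-1}\cup\gamma_i$, or lies on every path from $x_i$ to $y_i$ in
  $A_i$. Hence, given $z_{i-1}$, there are at most $b_i+6\ell+2$ choices for
  $z_i$, and the same bound holds for $z_1$. Given $z_i$, there are at most
  $(3\ell+1)d^{3\ell}$ choices for $\gamma_i$. After that, $A_i$ is
  determined by its intersection with $\gamma_{i-1}\cup\gamma_i$, which
  leaves at most $2^{6\ell+2}$ choices. The number of chains is therefore at
  most $e^{Ck\ell}\prod_ib_i$.

  \emph{Step 4: the link.} We now let chains start from any vertex, and
  define
  \begin{equation*}
    q(x,A,y)\defeq\lambda\sum_{\xi\text{ good}:\,(x_1,A(\xi),y_k)=(x,A,y)}
    w(\xi),\qquad
    \lambda\defeq\frac{e^{-C'k\ell\sqrt{\log N}}}{\prod_ib_i}.
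  \end{equation*}
  If $C'$ is large enough, then \eqref{eq:glued} and Step~3 imply
  \eqref{eq:link}. Since a chain is good with probability at least $1/2$,
  $\abs q\ge\frac\lambda2\prod_i\abs{q_i}$. Moreover,
  $Q\le\lambda Q_1\sP^{3\ell}Q_2\cdots\sP^{3\ell}Q_k$ entrywise, and so
  $\norm Q\le\lambda\prod_i\norm{Q_i}$. Both bounds follow.
\end{proof}

We measure the price of spacers as follows. A number $r\in\R$ is
\emph{attainable} if there are $t>0$ and $K<\infty$ such that for every
$j\ge0$ there is a link $q$ of size $K3^j$ with
\begin{equation}
  \label{eq:attainable}
  \kappa(q)\le\exp(-2^jt)\qquad\text{and}\qquad\abs q\ge\exp(-r2^jt).
\end{equation}
Since the mass of a link is at most its size, every attainable number is
non-negative. A single link suffices to produce one.

\begin{lemma}
  \label{lem:doubling}
  There are constants $N_0,C_0$ with the following property. If a link $q$
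  of size $N\ge N_0$ satisfies $2\kappa(q)\le e^{-t}$ for some $t>0$, then
  \begin{equation}
    \frac{\log(1/\abs q)+C_0(\log N)^{3/2}}t
  \end{equation}
  is attainable.
\end{lemma}

\begin{proof}
  Consider the chain made of two copies of $q$. By
  Lemma~\ref{lem:interaction}, $E[\mathcal I]\le C\ell^2N^2\rho^\ell$, which
  is at most $d^{-3}/2$ for $\ell=\lceil C\log N\rceil$ and $C$ large. Let
  $N_0$ be such that $6\ell\le N$ whenever $N\ge N_0$.
  Lemma~\ref{lem:chain} then gives a link $q'$ of size $3N$ with
  $2\kappa(q')\le(2\kappa(q))^2$ and
  $\abs{q'}\ge\abs q^2\exp(-C(\log N)^{3/2})$. After $j$ iterations we have a
  link of size $3^jN$ with contraction at most $\exp(-2^jt)$. Minus the
  logarithm of its mass is at most
  \begin{equation*}
    2^j\Big(\log(1/\abs q)+C\sum_{i\ge0}2^{-i-1}\big(\log(3^iN)\big)^{3/2}\Big),
  \end{equation*}
  and the series is at most $C(\log N)^{3/2}$.
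\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
  We first check that attainable numbers exist. Fix $l$ with $\rho^l<1/2$.
  Let $q(x,A,y)$ be $a$ times the probability that a simple random walk of
  $l$ steps from $x$ has trace $A$ and ends at $y$. Every pattern has
  positive probability, so $q$ is a link if $a>0$ is small. Its kernel is
  $a\sP^l$, and Lemma~\ref{lem:doubling} applies. Thus the infimum $r_*$ of
  the attainable numbers lies in $[0,\infty)$.

  Suppose now that $\tau\defeq\sigma-1/2>0$. Fix an attainable
  $r<r_*+\tau/7$, together with $t$ and $K$ as in \eqref{eq:attainable}. Let
  $n\to\infty$ along a sequence on which $\chi_n=n^{\sigma+o(1)}$. We use
  two links.

  The first one consists of large clusters. With $b=n^{1/2+\tau/3}$, let
  \begin{equation*}
    q_{\mathrm L}(x,A,y)\defeq P[\cC_x=A]\,1_{\{\abs A\le n,\ b_A(x,y)\le b\}}.
  \end{equation*}
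  It has size $n$ and length $b$. By Lemma~\ref{lem:bridges} and Markov's
  inequality, $\abs{q_{\mathrm L}}\ge\chi_n/2$ for large $n$, whence
  $\abs{q_{\mathrm L}}/b\ge n^{2\tau/3-o(1)}$. It is symmetric in $x$ and
  $y$, and
  \begin{equation*}
    J^\pm(o,u)\le\frac2{\chi_n}E\big[\abs\cC;u\in\cC,\ \abs\cC\le n\big].
  \end{equation*}
  So, by \eqref{eq:average}, it has width $2$.

  The second one is a spacer. Choose $j$ such that $T\defeq2^jt$ lies in
  $[2\log n,4\log n]$, and let $q_{\mathrm S}$ be the link from
  \eqref{eq:attainable}. For large $n$ it has size $N_{\mathrm S}=(\log n)^2$,
  because $\log_23<2$. Moreover $\kappa(q_{\mathrm S})\le e^{-T}\le n^{-2}$
  and $\abs{q_{\mathrm S}}\ge e^{-rT}$.

  Consider the chain that alternates $m=\lceil\log n\rceil$ copies of
  $q_{\mathrm S}$ with $m$ copies of $q_{\mathrm L}$, with
  $\ell=\lceil C_1\log\log n\rceil$. Any two large pieces have a spacer
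  between them, so by Lemma~\ref{lem:interaction} their expected interaction
  is at most $C/n$. For every other remote pair it is at most
  $C\rho^\ell N_{\mathrm S}^2$. Here we use that $q_{\mathrm L}$ has width
  $2$. Therefore
  \begin{equation*}
    E[\mathcal I]\le C(m\ell)^2\big(n^{-1}+\rho^\ell(\log n)^4\big),
  \end{equation*}
  which tends to zero if $C_1$ is large enough. Lemma~\ref{lem:chain} gives,
  for large $n$, a link $q$ of size $n^2$ with $2\kappa(q)\le4e^{-mT}$ and
  \begin{equation*}
    \abs q\ge\Big(e^{-C\ell\sqrt{\log n}}\,
    \frac{\abs{q_{\mathrm S}}}{N_{\mathrm S}}\,
    \frac{\abs{q_{\mathrm L}}}b\Big)^m
    \ge\big(e^{-rT}n^{2\tau/3-o(1)}\big)^m
    \ge e^{-(r-\tau/6+o(1))mT}.
  \end{equation*}
  Since $mT\ge2(\log n)^2$, Lemma~\ref{lem:doubling} produces an attainable
  number that is at most $r-\tau/6+o(1)$. For large $n$ this is smaller than
  $r_*$, a contradiction. Hence $\sigma\le1/2$.
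\end{proof}

By Theorem~\ref{thm:cont} the critical cluster is finite, so that
$\theta_n(h^*)\le\sum_{j\ge0}\chi_{2^{j+1}n}(h^*)/(2^jn)$.
Proposition~\ref{prop:upper} therefore gives
\begin{equation}
  \label{eq:upper}
  \theta_n(h^*)\le n^{-1/2+o(1)}\qquad\text{and}\qquad
  S_n(h^*)\le n^{1/2+o(1)}.
\end{equation}

\section{Lower bound on the size of the critical cluster}
\label{sec:lower}

In this section we complete the proof of Theorem~\ref{thm:tail}. The main
step is the following statement: raising the height by slightly more than
$S_n/n$ destroys clusters of size $n$.

\begin{proposition}
  \label{prop:kill}
  For every $\eps\in(0,1)$ and $a>0$ there is $n_0$ such that, for all
  $n\ge n_0$, $h\in\R$ and $s\in[1,n^{1-\eps}]$,
  \begin{equation}
    S_n(h)\le s\quad\text{implies}\quad
    \theta_n(h+sn^{\eps-1})\le n^{-a}.
  \end{equation}
\end{proposition}

We need two classical inequalities. The first is the two-function form of
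the OSSS inequality \cite[Section~3.3]{OSSS05}, whose proof applies to
arbitrary coordinate spaces. Let $f$ and $f'$ be $\{0,1\}$-valued functions
of finitely many independent variables. Suppose that an algorithm determines
$f'$ by reading these variables one at a time, and reads the $i$-th one with
probability $\delta_i$. Then
\begin{equation}
  \label{eq:osss}
  \Cov(f,f')\le\sum_i\delta_i\operatorname{Inf}_i(f),
\end{equation}
where $\operatorname{Inf}_i(f)$ is the probability that resampling the
$i$-th variable changes $f$.

The second is Nelson's hypercontractive inequality \cite[Chapter~5]{Jan97}.
Let $\phi$ and $\psi$ be jointly Gaussian, and suppose that the correlation
between any linear functional of $\phi$ and any linear functional of $\psi$
is at most $\sqrt\eta$. Then, for $p\ge1$ and every function $X$ of $\phi$,
\begin{equation}
  \label{eq:nelson}
  \norm[\big]{E[X\mid\psi]}_{L^p}\le\norm X_{L^{1+\eta(p-1)}}.
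\end{equation}

\begin{lemma}
  \label{lem:diffineq}
  Let $\eps\in(0,1)$ and $a>0$. There is $C=C(\GG,\eps,a)$ such that for all
  $n\ge1$ and $h\in\R$ for which $v\defeq(1+S_n(h))/n$ satisfies
  $n^\eps v\le1/8$,
  \begin{equation}
    \theta_n(h)\le-Cn^\eps v\,\theta_n'(h)+Cn^{-a}.
  \end{equation}
\end{lemma}

\begin{proof}
  In this proof constants depend on $\GG$, $\eps$ and $a$ only. Put
  $p=2(a+1)/\eps$ and $\eta=\eps/(2p)$.

  \emph{Step 1: freezing the long-range part.} By the Weierstrass theorem
  there is a polynomial $F$ with
  $0\le(1-\lambda)^{-1}-1/4-F(\lambda)^2\le\eta/2$ for all
  $\lambda\in[-\rho,\rho]$. The kernel $\sF=F(\sP)$ has a finite range $R$.
  We may thus write
  \begin{equation*}
    \phi=\tfrac12Z+\sF W+\psi,
  \end{equation*}
  where $Z$, $W$, $\psi$ are independent, $Z$ and $W$ are i.i.d.\ standard
  normal fields, and $\psi$ is a centred Gaussian field with covariance
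  $G-I/4-\sF^2\le\eta G$. The joint law is invariant, and the assumption of
  \eqref{eq:nelson} holds by the Cauchy--Schwarz inequality.

  Let $u_x\defeq E[(\abs{\cC_x}\wedge n)/n\mid\psi]$. The variable being
  conditioned takes values in $[0,1]$ and has mean at most $v$. Since
  $v\ge1/n$, \eqref{eq:nelson} gives
  $\norm{u_x}_{L^p}\le v^{1/(1+\eta(p-1))}\le n^{\eps/2}v$. Call $z$
  \emph{bad} if $u_x>n^\eps v$ for some $x\in B(z,2R+1)$. By Markov's
  inequality,
  \begin{equation}
    \label{eq:bad}
    P[z\text{ is bad}]\le Cn^{-\eps p/2}=Cn^{-a-1}.
  \end{equation}

  \emph{Step 2: influences.} We now condition on $\psi$. The function
  $f=1_{\{\abs\cC\ge n\}}$ depends only on the states in $\Lambda=B(o,n)$.
  Given also $W$, these states are independent, and $z$ is open with
  probability $\Phi(\zeta_z)$. Here $\zeta_z=2(\sF W+\psi-h)_z$ and $\Phi$
  is the standard normal distribution function. A vertex is \emph{pivotal}
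  if changing its state changes $f$; this does not depend on its own state.
  Let
  \begin{equation*}
    \pi_z\defeq E\big[2\Phi'(\zeta_z)1_{\{z\text{ is pivotal}\}}\bigm|\psi\big].
  \end{equation*}
  By Russo's formula, $\sum_zE[\pi_z]=-\theta_n'(h)$. Since
  $\Phi(1-\Phi)\le C\Phi'$, the influence of $Z_z$ is at most $C\pi_z$.

  To bound the influence of $W_y$, replace it by
  $W_y(t)=W_y\cos t+W_y'\sin t$, $t\in[0,\pi/2]$, with an independent copy
  $W_y'$. Along this path, $f$ changes only when a pivotal vertex changes
  its state. Averaging over $Z$, the expected number of such changes is
  \begin{equation*}
    \int_0^{\pi/2}\sum_z2\Phi'(\zeta_z(t))\,\abs{\sF(z,y)\dot W_y(t)}\,
    P[z\text{ is pivotal at time }t\mid W,W'_y,\psi]\,dt.
  \end{equation*}
  For each $t$, the variables $W_y(t)$ and $\dot W_y(t)$ are independent and
  standard normal. Hence the influence of $W_y$ is at most
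  $C\sum_{z\in B(y,R)}\pi_z$.

  \emph{Step 3: the algorithm.} Mark the vertices of $\Lambda$ independently
  with probability $1-e^{-1/n}$. Let $f'$ be the indicator that $o$ is
  joined to a marked vertex by an open path in $\Lambda$. The marks have no
  influence on $f$. To determine $f'$, read all marks and explore the
  clusters in $\Lambda$ of the marked vertices. The state of a vertex $x$ is
  tested by reading $Z_x$ and $(W_y)_{y\in B(x,R)}$. This is done only if
  $x$ is marked, or has a neighbour $x'$ that is joined to a marked vertex.
  Given $\psi$, a fixed $x'$ is so joined with probability at most $u_{x'}$.
  Thus $Z_y$ and $W_y$ are read with probability at most
  $C(1/n+\max_{x\in B(y,R+1)}u_x)$. By \eqref{eq:osss} and Step~2,
  \begin{equation}
    \label{eq:quenched}
    \Cov(f,f'\mid\psi)\le Cn^\eps v\sum_z\pi_z
    +C\sum_{z\text{ bad}}P[z\text{ is pivotal}\mid\psi].
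  \end{equation}

  \emph{Step 4: averaging.} We have
  $E[ff'\mid\psi]\ge(1-e^{-1})E[f\mid\psi]$ and $E[f'\mid\psi]\le u_o$.
  Since $n^\eps v\le1/8$, the mean of the left-hand side of
  \eqref{eq:quenched} is at least $\theta_n(h)/2-P[o\text{ is bad}]$. By
  mass transport, the mean of the last sum in \eqref{eq:quenched} equals
  \begin{equation*}
    E\big[\#\{x:o\text{ is pivotal for }\abs{\cC_x}\ge n\};\
    o\text{ is bad}\big].
  \end{equation*}
  Every such $x$ equals $o$, or lies in one of the clusters $\cC_i$ with
  $\abs{\cC_i}<n$. So there are at most $dn+1$ of them, and \eqref{eq:bad}
  completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kill}]
  As $S_n$ is non-increasing, $v\le2s/n$ at all heights above $h$. For large
  $n$, Lemma~\ref{lem:diffineq} applies there with $\eps/3$ and $a+1$ in
  place of $\eps$ and $a$. It shows that $y=\theta_n-n^{-a}/2$ satisfies
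  $y\le-Csn^{\eps/3-1}y'$ on $[h,\infty)$. Integrating, we get
  $y(h+sn^{\eps-1})\le\exp(-cn^{2\eps/3})$, which is at most $n^{-a}/2$ for
  large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
  The upper bound is \eqref{eq:upper}. For the lower bound we first show
  that
  \begin{equation}
    \label{eq:Slower}
    S_n(h^*)\ge n^{1/2-o(1)}.
  \end{equation}
  Otherwise there are $\eps\in(0,1/10)$ and arbitrarily large $n$ with
  $S_n(h^*)\le n^{1/2-3\eps}$. For such $n$, put $h_0=h^*-n^{-1/2}$ and
  $s=n^{1/2-2\eps}$. By Lemma~\ref{lem:window}(a), $S_n(h_0)\le s$ if $n$ is
  large. Define
  \begin{equation*}
    n_j=n^{2^j},\qquad h_{j+1}=h_j+2sn_j^{\eps-1},\qquad j\ge0.
  \end{equation*}
  If $S_{n_j}(h_j)\le2s$, then Proposition~\ref{prop:kill} gives
  $\theta_{n_j}(h_{j+1})\le n_j^{-3}$, and therefore
  \begin{equation*}
    S_{n_{j+1}}(h_{j+1})\le S_{n_j}(h_j)+n_j^2\theta_{n_j}(h_{j+1})
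    \le S_{n_j}(h_j)+1/n_j.
  \end{equation*}
  As $\sum_j1/n_j\le1\le s$, the bound $S_{n_j}(h_j)\le2s$ holds for all $j$
  by induction. It follows that $\theta$ vanishes at $h_\infty=\lim_jh_j$.
  But $h_\infty\le h_0+4n^{-1/2-\eps}<h^*$ for large $n$, which contradicts
  the definition of $h^*$. This proves \eqref{eq:Slower}.

  Now fix $\eps>0$ and let $m=\lceil n^{1+\eps}\rceil$. By \eqref{eq:upper}
  and \eqref{eq:Slower},
  \begin{equation*}
    \theta_n(h^*)\ge\frac{S_m(h^*)-S_n(h^*)}m\ge m^{-1/2-o(1)}.
  \end{equation*}
  Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Behaviour near the critical height}
\label{sec:near}

It remains to pass from the critical height to nearby ones. This is done
with Lemma~\ref{lem:window} and Proposition~\ref{prop:kill}. Below the
threshold we also use that the bound of Proposition~\ref{prop:apriori} is
uniform in the height. We take $J=[h^*-1,h^*+1]$ and write
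$\delta=\abs{h-h^*}$.

\begin{proof}[Proof of Theorem~\ref{thm:near}]
  Let $m=\lfloor\delta^{-2}\rfloor$. Applying Lemma~\ref{lem:window}(a) in
  both directions, and then Theorem~\ref{thm:tail}, we obtain
  \begin{equation}
    \label{eq:windowtail}
    \theta_m(h^*\pm\delta)=\delta^{1+o(1)}\qquad\text{as }\delta\downarrow0.
  \end{equation}
  Since $\theta\le\theta_m$ and $E[\abs\cC^k]\ge m^k\theta_m$, this gives the
  upper bound in \eqref{eq:beta} and the lower bound in \eqref{eq:gamma}.

  For the lower bound in \eqref{eq:beta}, fix $a\in(0,1)$ and suppose that
  $\theta(h^*-\delta)\le\delta^{1+a}$ for arbitrarily small $\delta$. Let
  $\alpha$ be as in Proposition~\ref{prop:apriori} and
  $n=\lceil\delta^{-2/\alpha}\rceil$. For small $\delta$ of this kind,
  \begin{equation*}
    S_n(h^*-\delta)\le n\theta(h^*-\delta)+Cn^{1-\alpha}
    \le2n\delta^{1+a}\eqqcolon s.
  \end{equation*}
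  With $\eps=a\alpha/4$ we have $s\ge1$ and
  $sn^{\eps-1}\le4\delta^{1+a/2}\le\delta$. Proposition~\ref{prop:kill} then
  yields $\theta_n(h^*)\le n^{-1}$, which contradicts
  Theorem~\ref{thm:tail}. Hence $\theta(h^*-\delta)\ge\delta^{1+o(1)}$.

  For the upper bound in \eqref{eq:gamma}, fix $a\in(0,1)$ and put
  $\eps=a/12$, so that $(2+a)(1/2-2\eps)\ge1$. Let $\delta$ be small and
  $n\ge\delta^{-2-a}$. By \eqref{eq:upper},
  $S_n(h^*)\le s\defeq n^{1/2+\eps}$, and $sn^{\eps-1}\le\delta$. So
  Proposition~\ref{prop:kill} gives $\theta_n(h^*+\delta)\le n^{-k-1}$. For
  smaller $n$ we use $\theta_n(h^*+\delta)\le\theta_n(h^*)$ and
  \eqref{eq:upper}. Therefore
  \begin{equation*}
    E\big[\abs{\cC_o^{h^*+\delta}}^k\big]
    \le k\sum_{n\ge1}n^{k-1}\theta_n(h^*+\delta)
    \le\delta^{-(2+a)(k-1/2)-o(1)}.
  \end{equation*}
  Letting $a\downarrow0$ completes the proof.
\end{proof}

\end{document}
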